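\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[left=3cm,right=3cm,top=2cm,bottom=2cm]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ee}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\clip}{\operatorname{clip}}

\title{Exponential Lower Bounds for Properly Learning Convex Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

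\begin{abstract}
A convex set in $\RR^d$ can be learned to constant accuracy from labeled Gaussian examples in time $2^{\tilde O(\sqrt d)}$, but the known algorithm returns a set that need not be convex. De, Nadimpalli and Servedio asked whether the same running time can be achieved by a proper learner, that is, one whose output is convex. We give a negative answer in two forms. First, we construct a convex set for which every approximation by a projected spectrahedron, to a small absolute constant error, has size $2^{\Omega(d)}$. This bound is unconditional, it is optimal up to the constant in the exponent, and it rules out every learner whose output is a linear, second-order cone or semidefinite program. Second, we show that a proper learner with any output format and running time $2^{o(d)}$ would refute random 3SAT at constant clause density in subexponential time, contrary to the exponential form of Feige's hypothesis. Both results also hold for Lipschitz convex regression, where an unconstrained fit takes only polynomial time.
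\end{abstract}

\section{Introduction}

Convexity is among the most common shape constraints in statistics and in learning theory. In this paper we study the cost of imposing it in high dimensions. Let $K\subseteq\RR^d$ be an unknown convex set, and suppose we observe independent points $y^{(1)},y^{(2)},\dots$ from the standard Gaussian measure $\gamma$, each labeled according to whether it lies in $K$. The goal is to find a set $L$ with $\gamma(K\triangle L)\le\ee$, for a small constant $\ee$. A learning algorithm is \emph{proper} if $L$ is itself convex. This matters, for example, when $L$ is to serve as a constraint in a later optimization problem.

The simplest proper estimator is
\begin{equation}\label{e:hull}
\hat K=\operatorname{conv}\{y^{(i)}: y^{(i)}\in K\},
\end{equation}
and a routine net argument shows that it succeeds with $2^{O(d\log d)}$ examples. One can do much better if convexity of the output is not required. Klivans, O'Donnell and Servedio \cite{KOS} showed that polynomial regression succeeds in time $2^{\tilde O(\sqrt d)}$, and that $2^{\Omega(\sqrt d)}$ examples are necessary. For monotone Boolean functions, whose theory is closely parallel, the corresponding gap between proper and improper learning was closed by Lange, Rubinfeld and Vasilyan \cite{LRV}. This led De, Nadimpalli and Servedio \cite[Section 1.1]{DNS} to ask for a proper learner for convex sets that runs in time $2^{\tilde O(\sqrt d)}$, and to ask what its output could look like.

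The candidate suggested in \cite{DNS} is an intersection of halfspaces. A richer candidate comes from the work of O'Reilly and Chandrasekaran \cite{OC}, who fit \emph{spectrahedral functions} $y\mapsto\lambda_{\max}(A_0+\sum_i y_iA_i)$ to data. We enlarge this class further by allowing auxiliary variables.

\begin{definition}\label{d:shadow}
A set $S\subseteq\RR^d$ is a \emph{spectrahedral shadow of size $r$} if there are real symmetric $r\times r$ matrices $A_i$ and $A'_j$ such that
\[
S=\Big\{y\in\RR^d: A_0+\sum_i y_iA_i+\sum_j w_jA'_j\succeq0\ \text{ for some real vector } w\Big\}.
\]
\end{definition}

This class contains the projections of polyhedra with $r$ facets, as well as the epigraphs and sublevel sets of spectrahedral functions of matrix size $r$.

\subsection{Our Contributions}

Our argument resembles the indirect method by which \cite{OC} bounds the expressive power of a model class: an approximation that is too good would yield a statistical procedure that is too good. In \cite{OC} the procedure is an estimator, and it is compared with a minimax lower bound. In our setting this comparison cannot give more than $2^{\tilde O(\sqrt d)}$, because that many examples suffice for estimation. Our bounds rest on a testing problem.

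First, in Section \ref{s:expressive} we construct the hard sets. A spectrahedral function is the maximum of a quadratic form whose coefficients depend on the input. Our sets are epigraphs of the analogous maximum for a sparse polynomial of higher degree. We show that \emph{every} convex approximation of such a set distinguishes random systems of parity equations from nearly satisfiable ones (Theorem \ref{t:test}). We then show that small spectrahedral shadows cannot perform this test (Theorem \ref{t:fool}). It follows that approximation to a small absolute constant error requires size $2^{\Omega(d)}$ (Theorem \ref{t:approx}). No complexity assumption is used.

Second, in Section \ref{s:computational} we remove the restriction on the form of the output. The labels of our sets are easy to compute at all but an exponentially small fraction of points, so a learner can be simulated on them. A proper learner with running time $T(d)$ then refutes random 3SAT with $n$ variables and $O(n)$ clauses in time polynomial in $n$ and $T(O(n))$ (Theorem \ref{t:refute}). The resulting lower bound is conditional. If refutation requires exponential time, then so does proper learning, and \eqref{e:hull} is optimal up to the logarithm in the exponent.

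\subsection{Related Work}

Our results touch three lines of research.

The first is learning and approximation in Gaussian space. Proper learners that use few examples, but are not computationally efficient, are known for convex sets \cite{CFSS} and for Lipschitz convex functions \cite{FMMN}. Efficient proper learners are known for functions of a few halfspaces \cite{TV}. For approximation by intersections of halfspaces, \cite{DNS} proves a lower bound of $2^{\Omega(\sqrt d)}$, and one of the proofs there also proceeds through a statistical lower bound. Gorodzha, Hoehner and Kur \cite[Corollary 3]{GHK} deduce from a sparsification theorem of Nadimpalli \cite{Nad} that $2^{O(d)}$ halfspaces always suffice for constant error. Theorem \ref{t:approx} shows that this exponent cannot be improved, even with semidefinite constraints and projections. We know of no earlier lower bound for proper learning of convex sets beyond the sample bound of \cite{KOS}.

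The second is lower bounds for semidefinite lifts. Lee, Raghavendra and Steurer \cite{LRS} introduced the strategy, which we follow, of approximating one side of a semidefinite factorization by the square of a low-degree matrix polynomial. Our truncation step is in the spirit of pseudo-calibration \cite{BHKKMP}, and the induction in Lemma \ref{l:sos} resembles the proof of matrix hypercontractivity in \cite{BRW}. Lower bounds for refuting random constraint systems are known for sums of squares \cite{Gri,Sch} and for general linear programs \cite{BCR}. An exponential lower bound for semidefinite lifts of the matching polytope was announced recently \cite{OAI}; in terms of the dimension $d$ it is $2^{\Omega(\sqrt d)}$. We have not compared its method with ours, and we make no priority claim for Lemma \ref{l:sos} on its own.

The third is average-case complexity. The refutation hypothesis, and the passage from 3SAT to parity equations that we use, are due to Feige \cite{Fei}. Daniely, Linial and Shalev-Shwartz \cite{DLS} used hypotheses of this kind to prove hardness of improper learning, by encoding a formula in the training examples. In our reduction the examples do not depend on the signs of the formula. The signs enter only through a single query to the learned set.

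\subsection{Notation}

We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for vector norms, $\|\cdot\|_F$ and $\|\cdot\|_{op}$ for matrix norms, $\dist$ for Euclidean distance, and $B(p,\rho)$ for a closed Euclidean ball. The coordinatewise product is $\odot$, the all-ones matrix is $J$, and $\clip_R$ truncates each coordinate to $[-R,R]$. For a vector $a$ and an index set $I$, put $a_I=\prod_{i\in I}a_i$. On functions on $\{\pm1\}^M$, the noise operator $T_\kappa$ multiplies the monomial $b_I$ by $\kappa^{|I|}$.

Throughout, $\Delta$ is a sufficiently large absolute constant, which we take to be the twentieth power of an integer. The integer $n$ is large in terms of $\Delta$, and $o(1)$ refers to $n\to\infty$. In the proofs, the constants in $O(\cdot)$ do not depend on $\Delta$.

\section{Expressiveness of spectrahedral shadows via testing bounds}\label{s:expressive}

In this section we define the hard sets and show that their convex approximations solve a testing problem. We then bound the performance of spectrahedral shadows on that problem and compare the two results.

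\subsection{The Target Sets}

We use two choices of parameters: $(k,\Lambda)=(6,\Delta^{3/5})$ for Theorem \ref{t:approx}, and $(k,\Lambda)=(3,\Delta^{19/20})$ for Theorem \ref{t:refute}. In both cases put
\[
R=\lceil\log\Delta\rceil,\qquad \Gamma=4R\sqrt\Delta,\qquad \mu=400\Lambda/\Delta .
\]
Both $\Gamma/\Lambda$ and $\mu$ tend to zero as $\Delta$ grows.

Let $H$ be a list of $M$ subsets of $[n]$ of size $k$, called edges. We say that $H$ is \emph{admissible} if $\Delta n/2\le M\le\Delta n$ and every vertex lies in at most $2k\Delta$ edges. For $a\in\RR^n$ let $\chi(a)=(a_e)_{e\in H}\in\RR^M$. A vector $\sigma\in\{\pm1\}^M$ encodes the parity equations $z_e=\sigma_e$, and we set
\[
\val(\sigma)=\max_{z\in\{\pm1\}^n}\langle\sigma,\chi(z)\rangle/M .
\]
For $a\in[-1,1]^n$, $x\in\RR^n$ and $b\in\RR^M$, define
\begin{align}
\Phi(a;x,b)&=\Lambda\Big(\langle a,x\rangle-\tfrac12\|a\|_2^2\Big)+\sum_{e\in H}\Big(a_e\clip_R(b_e)+(|b_e|-R)_+\Big),\nonumber\\
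f(x,b)&=\frac1{\Delta\sqrt n}\max_{a\in[-1,1]^n}\Phi(a;x,b).\label{e:f}
\end{align}
As a function of $b_e$, each summand is piecewise linear with slopes $-1\le a_e\le1$ from left to right. Hence $f$ is convex. It is $1$-Lipschitz because $\Lambda^2n+M\le\Delta^2n$. A \emph{target} for $H$ is a convex set of the form
\[
K=\{(x,b,t)\in\RR^n\times\RR^M\times\RR: f(x,b)\le\theta+t\},\qquad \Delta\le\theta-\EE_\gamma f\le3\Delta .
\]
Its dimension is $d=n+M+1\le2\Delta n$. By Gaussian concentration, $\gamma(K^c)\le e^{-\Delta^2/4}$.

Write each edge as $e=\{e_1,\dots,e_k\}$. We call $b$ \emph{regular} if
\begin{equation}\label{e:regular}
\Big|\sum_{e\in H}\clip_R(b_e)\,u^{(1)}_{e_1}\cdots u^{(k)}_{e_k}\Big|\le\Gamma n\qquad\text{for all }u^{(1)},\dots,u^{(k)}\in[-1,1]^n .
\end{equation}
By multilinearity it is enough to check the $2^{kn}$ choices of sign vectors. For Gaussian $b$, each choice fails with probability at most $2e^{-8n}$ by Hoeffding's inequality. So $b$ is regular with probability at least $1-2e^{-n}$.

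\subsection{Convex Approximations Are Tests}

For $L\subseteq\RR^d$, define the slice $L_0=\{b\in\RR^M:(0,b,0)\in L\}$. The slice has Gaussian measure zero in $\RR^d$. The next result shows that it is nevertheless strongly constrained when $L$ is convex and close to a target.

\begin{theorem}\label{t:test}
There is a constant $\ee_0>0$, depending only on $\Delta$, such that the following holds for all large $n$. Let $K$ be a target for an admissible $H$, and let $L$ be a convex set with $\gamma(K\triangle L)\le\ee_0$.
\begin{itemize}
\item[(a)] The set $L$ contains $B(0,200)$. Moreover, $\sigma/2\in L_0$ for all but a fraction $6e^{-\Delta^2/4}$ of the vectors $\sigma\in\{\pm1\}^M$.
\item[(b)] If $\val(\sigma)\ge1/2$ and $z$ is uniform on $\{\pm1\}^n$, then with probability at least $0.99$,
\[
\dist\big(\mu\,\sigma\odot\chi(z),L_0\big)\ge\mu\sqrt M/100 .
\]
\end{itemize}
\end{theorem}

\begin{proof}
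Take $\ee_0=10^{-6}e^{-400\Delta^5}$, so that $\gamma(L^c)\le2e^{-\Delta^2/4}$.

(a) If a point of $B(0,200)$ were missing from $L$, then $L$ would miss an open halfspace of measure at least $\PP(N(0,1)>200)$. This is impossible for large $\Delta$. Next, condition $\gamma$ on $\sgn(b)=\sigma$. The resulting measure is log-concave with centroid $(0,\sqrt{2/\pi}\,\sigma,0)$. By Gr\"unbaum's inequality for log-concave measures \cite{LV}, every halfspace containing the centroid has measure at least $1/e$. So if the centroid is not in $L$, the conditional measure of $L^c$ is at least $1/e$. This can happen for at most a fraction $e\gamma(L^c)$ of the vectors $\sigma$. For the others, $\sigma/2\in L_0$ because $0\in L_0$.

(b) Replacing $\sigma$ by $\sigma\odot\chi(z^*)$ for an optimal $z^*$ does not change the law of $\sigma\odot\chi(z)$. We may thus assume $\sum_e\sigma_e\ge M/2$. Let $Z$ be the set of $z$ for which the claimed inequality fails. For every $z$ choose $v(z)\in\RR^M$ with
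\[
\|v(z)-\mu\,\sigma\odot\chi(z)\|_2\le\mu\sqrt M/100,
\]
and with $v(z)\in L_0$ whenever $z\in Z$. Let $y=(x,b,t)$ be Gaussian, put $z=\sgn(x)$ and $\tau=5\Delta^2/\sqrt n$, and define
\[
y'=(x',b',t')=(1-\tau)y+\tau\,(0,v(z),0).
\]
If $y\in L$ and $z\in Z$, then $y'\in L$ by convexity. Therefore
\begin{equation}\label{e:three}
\PP(z\in Z)\le\gamma(L^c)+\PP(y'\in L\setminus K)+\PP(y'\in K).
\end{equation}
It suffices to show that each of the last two terms is at most $10^{-3}$.

For the first of them, put $\rho=(1-\tau)^2$. In dimension $q$, the density of $N(w,\rho I)$ with respect to the standard Gaussian has second moment $(\rho(2-\rho))^{-q/2}\exp(\|w\|_2^2/(2-\rho))$. The vector $x'$ has law $N(0,\rho I)$ and determines $z=\sgn(x')$. Given $x'$, the vector $(b',t')$ has law $N(w,\rho I)$ with $\|w\|_2^2\le4\tau^2M$. Since $\rho(2-\rho)\ge1-4\tau^2$, the density of $y'$ with respect to $\gamma$ has second moment at most $e^{8\tau^2d}\le e^{400\Delta^5}$. By the Cauchy--Schwarz inequality, $\PP(y'\in L\setminus K)\le10^{-3}$.

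For the second, let $a^\circ=\clip_1(x)$. With probability $1-o(1)$, the vector $b$ is regular and
\begin{equation}\label{e:typical}
\|x\|_1\le n,\qquad \sum_{e:\,|b_e|>R}|b_e|\le n,\qquad \langle\chi(a^\circ),\sigma\odot\chi(z)\rangle\ge0.03M .
\end{equation}
The first two bounds follow from the law of large numbers and $e^{-R^2/2}\le1/\Delta$. The third quantity equals $\sum_e\sigma_e|a^\circ_e|$. Its mean is at least $M/32$, because $\EE|a^\circ_j|>0.63$ and $0.63^6>1/16$. Its variance grows at most linearly in $n$, because the degrees are bounded, so Chebyshev's inequality applies.

Assume these events, and let $a^*$ attain the maximum in \eqref{e:f}. The point $a^\circ$ maximizes the strongly concave function $\langle a,x\rangle-\|a\|_2^2/2$ on the cube. Comparing $\Phi$ at $a^*$ and at $a^\circ$, and using \eqref{e:regular}, gives $\frac\Lambda2\|a^*-a^\circ\|_2^2\le2\Gamma n$. Define $g\in[-1,1]^M$ by $g_e=a^*_e$ if $|b_e|\le R$, and $g_e=\sgn(b_e)$ otherwise. Then
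\[
\|g-\chi(a^\circ)\|_1\le2n+2k\Delta\|a^*-a^\circ\|_1\le2n+8kM\sqrt{\Gamma/\Lambda}\le0.005M .
\]
Combining this with \eqref{e:regular} and \eqref{e:typical}, we obtain
\[
\langle g,v(z)\rangle\ge\mu M(0.03-0.005-0.01)\ge3\Lambda n,\qquad
\langle g,b\rangle\le(\Gamma+2)n\le\Lambda n,\qquad
\langle a^*,x\rangle\le n .
\]
The vector $(\Lambda a^*,g)$ is a subgradient of $\Delta\sqrt n\,f$ at $(x,b)$. Hence
\[
f(x',b')-f(x,b)\ge\frac\tau{\Delta\sqrt n}\Big(\langle g,v(z)-b\rangle-\Lambda\langle a^*,x\rangle\Big)\ge5\Delta\Lambda\ge5\Delta .
\]
Now $y'\in K$ forces $f(x,b)-\EE_\gamma f-(1-\tau)t\le-2\Delta$, which has probability at most $e^{-\Delta^2}$ by Gaussian concentration. So $\PP(y'\in K)\le e^{-\Delta^2}+o(1)\le10^{-3}$, and \eqref{e:three} completes the proof.
\end{proof}

\subsection{Limits of Semidefinite Tests}

A random sign vector is \emph{$q$-wise independent} if any $q$ of its coordinates are independent and unbiased. We show that if a small spectrahedral shadow contains most sign vectors, then it nearly contains a fixed multiple of such a random vector.

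\begin{theorem}\label{t:fool}
Let $S\subseteq\RR^M$ be a spectrahedral shadow of size $r$ that contains all but a fraction $\delta<1$ of $\{\pm1\}^M$. Let $\xi\in\{\pm1\}^M$ be $4\ell$-wise independent, where $1\le\ell\le M/4$. If $0<\kappa\le\frac1{50}(\ell/M)^{1/4}$, then
\[
\EE\,\dist(\kappa\xi,S)\le\sqrt M\Big(2\sqrt\delta+6(r+1)^{7/2}e^{-\ell}\Big).
\]
\end{theorem}

The proof uses the following known results. Part (i) combines the factorization theorem for lifts \cite{GPT} with the rescaling theorem of \cite{BDP}. (One first restricts to the affine hull of the feasible set and compresses the pencil so that it is strictly feasible. The extra row and column hold the constant from duality.) Part (ii) is \cite[Theorem 9.22]{OD}.

\begin{proposition}\label{p:known}
\begin{itemize}
\item[(i)] Let $S$ be a spectrahedral shadow of size $r$. Take finitely many points $b\in S$ and finitely many affine functions $p$ that are nonnegative on $S$, with all values $p(b)$ at most $N$. Then there are positive semidefinite matrices $A(b)$ and $C(p)$ of order $s=r+1$, with operator norms at most $\sqrt{sN}$, such that $p(b)=\tr(A(b)C(p))$.
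\item[(ii)] A real polynomial $u$ of degree at most $q$ on $\{\pm1\}^M$ satisfies $(\EE u^2)^{1/2}\le e^q\,\EE|u|$.
\end{itemize}
\end{proposition}

The main ingredient is a sum-of-squares representation of a smoothed matrix-valued function, with a Gram matrix whose high-degree blocks are small.

\begin{lemma}\label{l:sos}
Let $0<\kappa\le1/2$ and $\lambda=1/(2\kappa^2)$. Let $A$ map $\{\pm1\}^M$ to positive semidefinite matrices of order $s$. Then there is a positive semidefinite matrix $G=(G_{I,I'})_{I,I'\subseteq[M]}$, with blocks of order $s$, such that
\[
T_\kappa A(b)=\sum_{I,I'}b_Ib_{I'}G_{I,I'}\qquad\text{and}\qquad\sum_{I,I'}\lambda^{|I|+|I'|}\|G_{I,I'}\|_F^2\le\EE\|A\|_F^2 .
\]
\end{lemma}

\begin{proof}
First let $M=1$, and write $A(\pm1)=P\pm N$, so that $-P\preceq N\preceq P$. Define symmetric matrices $X\succeq0$ and $Y$ by $X\pm Y=(P\pm\kappa N)^{1/2}$. Then $X^2+Y^2=P$ and $XY+YX=\kappa N$. Hence
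\[
G=\begin{pmatrix}X^2&XY\\YX&Y^2\end{pmatrix}\succeq0
\]
represents $T_\kappa A(b)=P+\kappa bN$. Put $u=\|XY\|_F^2=\tr(X^2Y^2)$. Since $\tr(XYXY)\ge0$, we have $\kappa^2\|N\|_F^2\ge2u$.

Next, $P\pm\kappa N\preceq\big(\frac{1+\kappa}{1-\kappa}\big)^2(P\mp\kappa N)$. The square root is operator monotone, so $(1-\kappa)(X\pm Y)\preceq(1+\kappa)(X\mp Y)$. This says that $\pm Y\preceq\kappa X$. If $w$ is a unit eigenvector of $Y$ with eigenvalue $\nu$, it follows that $\nu^2\le\kappa^2(w^TXw)^2\le\kappa^2w^TX^2w$. Multiplying by $\nu^2$ and summing over an eigenbasis gives $\|Y^2\|_F^2\le\kappa^2u$. Also $\|X^2\|_F\le\|P\|_F$. Therefore
\[
\|X^2\|_F^2+2\lambda u+\lambda^2\|Y^2\|_F^2\le\|P\|_F^2+(2\lambda+\lambda^2\kappa^2)\frac{\kappa^2}2\|N\|_F^2=\|P\|_F^2+\frac58\|N\|_F^2\le\EE\|A\|_F^2 .
\]

We now argue by induction on $M$, for all orders $s$ at once. For each $b'\in\{\pm1\}^{M-1}$, apply the case $M=1$ to $A(b',\cdot)$, and call the resulting blocks $G_{ij}(b')$, where $i,j\in\{0,1\}$. The matrix $\tilde A(b')=(\lambda^{(i+j)/2}G_{ij}(b'))_{ij}$ is positive semidefinite of order $2s$, and $\EE\|\tilde A\|_F^2\le\EE\|A\|_F^2$. Let $\tilde G$ be the matrix given by the induction hypothesis for $\tilde A$. Identify subsets of $[M]$ with pairs $(I,i)$, where $I\subseteq[M-1]$ and $i\in\{0,1\}$, and set
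\[
G_{(I,i),(I',j)}=\lambda^{-(i+j)/2}(\tilde G_{I,I'})_{ij}.
\]
This matrix is positive semidefinite and has the same weighted norm as $\tilde G$. It represents $T_\kappa A$, because $T_\kappa$ is the composition of the noise operators in the last coordinate and in the first $M-1$ coordinates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:fool}]
For each value of $\xi$, choose an affine function $p_\xi(b)=h_\xi-\langle w_\xi,b\rangle$ that is nonnegative on $S$ and satisfies $p_\xi(\kappa\xi)=-\dist(\kappa\xi,S)$. We take $p_\xi=0$ if the distance is zero, and otherwise a supporting hyperplane of $S$ with unit normal $w_\xi$. Since $S$ contains a sign vector, $|h_\xi|\le\sqrt M$.

Apply Proposition \ref{p:known}(i) to these functions and to the sign vectors in $S$, with $N=2\sqrt M$. Put $A(b)=0$ for the remaining sign vectors, and let $\iota$ be their indicator function. Then
\begin{equation}\label{e:factor}
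p_\xi(b)=\tr(A(b)C_\xi)+h_\xi\,\iota(b)-\langle w_\xi,b\,\iota(b)\rangle\qquad\text{for all }b\in\{\pm1\}^M .
\end{equation}
All the matrices here have order $s=r+1$ and Frobenius norm at most $\alpha$, where $\alpha^2=2s^2\sqrt M$.

Take $G$ from Lemma \ref{l:sos} and factor it as $G_{I,I'}=V_I^TV_{I'}$. Define
\[
\Psi(b)=\sum_Ib_IV_I,\qquad Q(b)=\sum_{|I|\le\ell}b_IV_I .
\]
Then $\Psi^T\Psi=T_\kappa A$, and $\EE\|Q\|_F^2\le\EE\|\Psi\|_F^2=\EE\tr A\le\sqrt s\,\alpha$. The assumption on $\kappa$ gives $\lambda^2\ge e^{14}M/\ell$, so $\binom Mj\lambda^{-2j}\le e^{-13j}$ for $j>\ell$. By the Cauchy--Schwarz inequality and Lemma \ref{l:sos},
\[
\EE\|\Psi-Q\|_F^2=\sum_{|I|>\ell}\tr G_{I,I}\le\sqrt s\sum_{|I|>\ell}\|G_{I,I}\|_F\le\sqrt s\,\alpha\Big(\sum_{j>\ell}\binom Mj\lambda^{-2j}\Big)^{1/2}\le\sqrt s\,\alpha e^{-6\ell}.
\]
It follows that $\EE\|\Psi^T\Psi-Q^TQ\|_F\le2\sqrt s\,\alpha e^{-3\ell}$.

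Let $\Pi$ denote $T_\kappa$ followed by truncation to degree $2\ell$. This operator is a contraction in $L^2$, and $\EE\|T_\kappa A-\Pi A\|_F\le\kappa^{2\ell}\alpha\le\alpha e^{-3\ell}$. So $U=\Pi A-Q^TQ$ satisfies $\EE\|U\|_F\le3\sqrt s\,\alpha e^{-3\ell}$. Its entries have degree at most $2\ell$, and Proposition \ref{p:known}(ii) gives
\begin{equation}\label{e:U}
(\EE\|U\|_F^2)^{1/2}\le e^{2\ell}\sum_{i,j}\EE|U_{ij}|\le e^{2\ell}s\,\EE\|U\|_F\le3s^{3/2}\alpha e^{-\ell}.
\end{equation}

Now apply $\Pi$ to \eqref{e:factor} in the variable $b$, and then set $b=\xi$. The left side becomes $p_\xi(\kappa\xi)$. Since $\tr(Q^TQ\,C_\xi)\ge0$, we obtain
\[
\dist(\kappa\xi,S)\le\alpha\|U(\xi)\|_F+\sqrt M\,|(\Pi\iota)(\xi)|+\|(\Pi(b\,\iota))(\xi)\|_2 .
\]
The square of each term on the right is a fixed polynomial of degree at most $4\ell$ evaluated at $\xi$. Its expectation is therefore the same as under the uniform distribution. By \eqref{e:U}, the first term has mean at most $3s^{3/2}\alpha^2e^{-\ell}=6s^{7/2}\sqrt Me^{-\ell}$. Since $\Pi$ is a contraction, each of the other two has mean at most $\sqrt{\delta M}$.
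\end{proof}

\subsection{Approximation Lower Bound}

Comparing Theorems \ref{t:test} and \ref{t:fool} gives the main result of this section.

\begin{theorem}\label{t:approx}
There are absolute constants $\ee_0,c>0$ such that for every large $d$ there is a convex set $K\subseteq\RR^d$ with the following property. Every spectrahedral shadow $L$ with $\gamma(K\triangle L)\le\ee_0$ has size at least $2^{cd}$. The set $K$ is the epigraph of a $1$-Lipschitz convex function.
\end{theorem}

\begin{remark}
In particular, a learner that writes down a linear, second-order cone or semidefinite description of its output needs time $2^{\Omega(d)}$. This is so even if it is given unlimited examples and membership queries.
\end{remark}

\begin{proof}
Take $(k,\Lambda)=(6,\Delta^{3/5})$ and $\ell=\lfloor n/(400\sqrt\Delta)\rfloor$. By Lemma \ref{l:random} in the appendix, there is an admissible $H$ for which $\xi=\chi(z)$ is $4\ell$-wise independent when $z$ is uniform. Let $K$ be a target for $H$, and let $L$ be a shadow of size $r$ with $\gamma(K\triangle L)\le\ee_0$.

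The set $S=2L_0$ is also a shadow of size $r$. By Theorem \ref{t:test}(a), it contains all but a fraction $\delta=6e^{-\Delta^2/4}$ of the sign vectors. Put $\kappa=2\mu=800\Delta^{-2/5}$. We have $(\ell/M)^{1/4}\ge\Delta^{-3/8}/5$ and $2/5>3/8$, so Theorem \ref{t:fool} applies when $\Delta$ is large. Together with Theorem \ref{t:test}(b) for the all-ones vector $\sigma$, it gives
\[
\frac\mu{60}\le\frac{\EE\,\dist(\kappa\xi,S)}{\sqrt M}\le2\sqrt\delta+6(r+1)^{7/2}e^{-\ell}.
\]
Since $2\sqrt\delta\le\mu/120$, we conclude that $(r+1)^{7/2}\ge\mu e^\ell/720$, which is exponential in $n$.

For a prescribed $d$, take $n=\lfloor d/(2\Delta)\rfloor$ and add coordinates on which $K$ does not depend. By Fubini's theorem, in any $\ee_0$-approximation these coordinates can be fixed so that the error is still at most $\ee_0$.
\end{proof}

\section{Computational Lower Bounds}\label{s:computational}

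\subsection{The Refutation Algorithm}

We now allow the learner to output an arbitrary program. A program \emph{describes} a set $L$ if it accepts every rational point $p$ with $B(p,1)\subseteq L$ and rejects every rational point $p$ with $B(p,1)\cap L=\emptyset$. It may be randomized, with error probability at most $0.01$ at each such point. This is a weaker requirement than deciding membership exactly.

A \emph{proper learner with error $\ee$ and time $T$} is a randomized algorithm that, given labeled Gaussian examples of any convex set $K\subseteq\RR^d$, halts within $T(d)$ steps. With probability at least $0.9$, it must output a program that describes a convex set $L$ with $\gamma(K\triangle L)\le\ee$. The running time of the program must be bounded by a fixed polynomial in $T(d)$ and the length of its input. We take $T$ to be nondecreasing and time-constructible. Real numbers are read to whatever finite precision the algorithm requests.

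A random 3SAT formula of density $\Delta$ has $\Delta n$ independent clauses, each on three distinct uniformly random variables with uniformly random signs. An algorithm \emph{refutes} such formulas if it has two properties. On every satisfiable formula, it answers ``unsatisfiable'' with probability at most $1/3$. On at least half of all formulas, it does so with probability at least $2/3$. Feige's hypothesis \cite{Fei}, in its randomized form, is that this cannot be done in polynomial time for any constant $\Delta$. Its \emph{exponential form} is that it cannot be done in time $2^{o(n)}$. The known algorithms take exponential time at constant density \cite{RRS}, and sum-of-squares refutations need degree linear in $n$ \cite{Gri,Sch}.

In this section $(k,\Lambda)=(3,\Delta^{19/20})$. For an admissible $H$, let $W_{ij}$ be the number of edges containing both $i$ and $j$, with $W_{ii}=0$. We say that $H$ is \emph{expanding} if
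\[
\|W-(6\Delta/n)J\|_{op}\le\Delta^{0.91}.
\]
Suppose the edges of $H$ are the clauses of a formula, where the literal of variable $j$ in clause $e$ is true when $s_{ej}z_j=1$. Expanding the products below defines a vector $w$, a symmetric matrix $D$ with $|D_{ij}|\le W_{ij}$, and signs $\sigma_e=\prod_{j\in e}s_{ej}$:
\begin{equation}\label{e:fourier}
\sum_{e\in H}\prod_{j\in e}(1-s_{ej}z_j)=M-\langle w,z\rangle+\tfrac12z^TDz-\langle\sigma,\chi(z)\rangle .
\end{equation}

\begin{algorithm}[ht]
\caption{Refutation from Proper Learning}\label{a:refute}
\textbf{Input}: A 3SAT formula with $n$ variables and $\Delta n$ clauses.

\textbf{Step 1}: Delete every clause that contains a variable occurring more than $6\Delta$ times, and let $H$ be what remains. Check that $H$ is admissible and expanding, and that $\|w\|_1+\frac n2\|D\|_{op}\le M/2$. If a check fails, answer ``unknown''.

\textbf{Step 2}: Evaluate $f$ at one Gaussian point, round it to an integer, and add $2\Delta$ to obtain $\theta$. Run the learner on examples of $K=\{f\le\theta+t\}$, computing $f$ by Lemma \ref{l:label}.

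\textbf{Step 3}: Draw $z$ uniformly from $\{\pm1\}^n$, and run the learned program on $p=(0,\mu\,\sigma\odot\chi(z),0)$.

\textbf{Output}: ``Unsatisfiable'' if the program accepts within its time bound, and ``unknown'' otherwise.
\end{algorithm}

\subsection{Refutation Guarantee}

The analysis of Algorithm \ref{a:refute} rests on Theorem \ref{t:test} and on the lemmas in the appendix.

\begin{theorem}\label{t:refute}
There are absolute constants $\ee_0,c>0$ and $\Delta$ with the following property. If there is a proper learner for convex sets with error $\ee_0$ and time $T(d)\le2^{cd}$, then random 3SAT formulas of density $\Delta$ can be refuted in time polynomial in $n$ and $T(2\Delta n)$. In particular, under the exponential form of Feige's hypothesis, no proper learner with error $\ee_0$ runs in time $2^{o(d)}$.
\end{theorem}

\begin{remark}
To exclude the learner sought in \cite{DNS}, it is enough to assume that refutation at constant density is impossible in time $2^{\tilde O(\sqrt n)}$.
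\end{remark}

\begin{proof}
Take $\ee_0$ from Theorem \ref{t:test} and $c=1/(4\Delta)$, so that $T(d)\le2^{n/2}$. The bound on the running time follows from Lemma \ref{l:label}.

We first analyze Step 2 for a fixed admissible and expanding $H$. By Gaussian concentration, $K$ is a target with probability at least $0.999$. For each example we compute $f$ to accuracy $2^{-n}$ by Lemma \ref{l:label}. The label can be wrong only if $b$ is not regular or $|f(x,b)-\theta-t|\le2^{-n}$. Since $t$ is an independent Gaussian, this has probability at most $2^{2-n}$. So all labels are correct with probability $1-o(1)$. Consequently, with probability at least $0.89$, the program describes a convex set $L$ to which Theorem \ref{t:test} applies. We then say that Step 2 succeeds.

Suppose the formula is satisfiable and passes Step 1. The left side of \eqref{e:fourier} vanishes at a satisfying assignment, so $\val(\sigma)\ge1/2$. Assume that Step 2 succeeds and that $p+u\in L$ for some $\|u\|_2\le1$. Since $-200u\in L$, convexity gives $\frac{200}{201}p\in L$. Hence
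\[
\dist(\mu\,\sigma\odot\chi(z),L_0)\le\mu\sqrt M/201 .
\]
By Theorem \ref{t:test}(b), this has probability at most $0.01$. So the algorithm answers ``unsatisfiable'' with probability at most $0.11+0.01+0.01<1/3$.

Now let the formula be random. By Lemma \ref{l:random}, $H$ is admissible and expanding with probability at least $0.99$. Fix such an $H$; the signs $s_{ej}$ are still independent and uniform. We have $\EE\|w\|_1\le n\sqrt{6\Delta}$, so $\|w\|_1\le M/4$ with probability $1-O(\Delta^{-1/2})$. For sign vectors $u$ and $u'$, the quantity $u^TDu'$ is a sum of $M$ independent centered terms, each bounded by $6$. By Hoeffding's inequality and a union bound, $|u^TDu'|\le12n\sqrt\Delta$ for all $u,u'\in[-1,1]^n$ with probability $1-o(1)$. Lemma \ref{l:dominated} then gives $\frac n2\|D\|_{op}\le\Lambda n/4\le M/4$. So a random formula passes Step 1 with probability at least $0.98$.

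Step 2 does not use the signs, so $\sigma\odot\chi(z)$ is uniform and independent of its outcome. Assume that Step 2 succeeds. By Theorem \ref{t:test}(a) and $\mu\le1/4$, we have $2p\in L$ with probability at least $0.99$. In that case $B(p,1)\subseteq L$, because $B(0,2)\subseteq L$. In total, the algorithm answers ``unknown'' on a random formula with probability at most $0.02+0.11+0.01+0.01=0.15$. By Markov's inequality, the fraction of formulas on which it does so with probability above $1/3$ is at most $0.45$.
\end{proof}

Both main results carry over to convex regression.

\begin{corollary}\label{c:regression}
\begin{itemize}
\item[(a)] For every large $d$ there is a $1$-Lipschitz convex function $f$ on $\RR^d$ with the following property. If the epigraph of $F$ is a spectrahedral shadow and $\EE_\gamma|F-f|\le\ee_0$, then the shadow has size $2^{\Omega(d)}$.
\item[(b)] Theorem \ref{t:refute} also holds for regression algorithms. Such an algorithm is given the values of a $1$-Lipschitz convex function $f$ at Gaussian points, and must return a program that evaluates, to within $1/2$, a convex function $F$ with $\EE_\gamma|F-f|\le\ee_0$.
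\end{itemize}
\end{corollary}

\begin{remark}
By the Gaussian Poincar\'e identity for Hermite expansions, a $1$-Lipschitz function is within $\ee$ in $L^2(\gamma)$ of a polynomial of degree at most $1/\ee^2$. So polynomial regression fits it to constant accuracy in time polynomial in $d$. The exponential cost in Corollary \ref{c:regression} comes entirely from requiring the fit to be convex.
\end{remark}

\begin{proof}
Let $f$ be as in \eqref{e:f}, and put $L=\{F\le\theta+t\}$. This set is convex. Since the density of $t$ is less than one, $\gamma(K\triangle L)\le\EE_\gamma|F-f|$. Part (a) now follows from Theorem \ref{t:approx}. For part (b), comparing the computed value of $F$ with $\theta+t$ gives a program that describes $L$. Lemma \ref{l:label} supplies the values of $f$ to any requested precision, so the proof of Theorem \ref{t:refute} applies.
\end{proof}

\section{Discussion and Future Work}

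We have shown that convex sets, unlike monotone Boolean functions, are much harder to learn properly than improperly. This is unconditional for outputs given by semidefinite programs, and it rests on the hardness of refuting random 3SAT for general outputs. Several questions remain.

The constant $\ee_0$ is absolute but extremely small, and we have not tried to optimize it. It would be interesting to know whether the lower bounds persist for every constant error below $1/2$.

Theorem \ref{t:refute} concerns learning from random examples. A learner that makes membership queries may ask about points at which we cannot compute $f$. Theorem \ref{t:test} still applies to its output, but the resulting refutation algorithm needs preprocessing that depends on $H$. We do not know how to remove this, or how to replace Feige's hypothesis by a worst-case assumption.

Finally, the exponent $1/4$ in Theorem \ref{t:fool} is the reason that Theorem \ref{t:approx} uses edges of size six. If that theorem holds with $\kappa$ an absolute constant, then edges of size three would serve for both of our lower bounds.

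\appendix

\section{Lemmas for the Proofs of Theorems \ref{t:approx} and \ref{t:refute}}

We begin with a crude spectral bound. It separates the large and small coordinates of a test vector, as is standard for sparse random graphs \cite{FO}. In this appendix $\rho=\Delta^{1/10}$.

\begin{lemma}\label{l:spectral}
Let $X$ be a symmetric $n\times n$ matrix. Suppose that $|u^TXu|\le N_1n$ for all $u\in[-1,1]^n$, that every row has $\ell_1$ norm at most $N_2$, and that every principal submatrix of order at most $n/\rho^2$ has operator norm at most $N_3$. Then
\[
\|X\|_{op}\le\rho^4N_1+2N_2/\rho+2N_3 .
\]
\end{lemma}

\begin{proof}
Split a unit vector as $u=u_1+u_2+u_3$, according to whether $\sqrt n$ times the absolute value of a coordinate lies in $[0,\rho]$, $(\rho,\rho^2]$ or $(\rho^2,\infty)$. Then
\[
u^TXu=(u_1+u_2)^TX(u_1+u_2)+2u_3^TXu_1+u_3^TX(2u_2+u_3).
\]
In absolute value, the first term is at most $\rho^4N_1$. The second is at most $2N_2/\rho$, because $\|u_3\|_1\le\sqrt n/\rho^2$ and the entries of $Xu_1$ are bounded by $N_2\rho/\sqrt n$. The third is at most $2N_3$, because $u_2+u_3$ has at most $n/\rho^2$ nonzero entries.
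\end{proof}

In the next two lemmas, $(k,\Lambda)=(3,\Delta^{19/20})$ and $H$ is admissible and expanding.

\begin{lemma}\label{l:dominated}
If $X$ is symmetric, $|X_{ij}|\le RW_{ij}$ for all $i,j$, and $|u^TXu|\le6\Gamma n$ for all $u\in[-1,1]^n$, then $\|X\|_{op}\le\Lambda/2$.
\end{lemma}

\begin{proof}
The rows of $W$ sum to at most $12\Delta$. Since $H$ is expanding, the principal submatrices of $W$ of order at most $n/\rho^2$ have norm at most $\Delta^{0.91}+6\Delta^{0.8}$. By entrywise domination, the same bounds multiplied by $R$ hold for $X$. Lemma \ref{l:spectral} gives $\|X\|_{op}=O(R\Delta^{0.91})$, which is at most $\Lambda/2$ for large $\Delta$.
\end{proof}

\begin{lemma}\label{l:label}
There is an algorithm that, whenever $b$ is regular, computes $f(x,b)$ to within $2^{-q}$. On all inputs it runs in time polynomial in $n$, $q$ and $\log(2+\|x\|_2+\|b\|_2)$.
\end{lemma}

\begin{proof}
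Let $\psi(a)=\sum_e\clip_R(b_e)a_e$. For $a\in[-1,1]^n$, the entries of $\nabla^2\psi(a)$ are bounded by those of $RW$. Also, $u^T\nabla^2\psi(a)u$ is a sum of six expressions of the form in \eqref{e:regular}. So if $b$ is regular, Lemma \ref{l:dominated} gives $\|\nabla^2\psi(a)\|_{op}\le\Lambda/2$ on the whole cube. It follows that $\Phi(\cdot\,;x,b)$ is concave there, and that the projected gradient step
\[
a\mapsto\clip_1\big(a+\Lambda^{-1}\nabla_a\Phi\big)=\clip_1\big(x+\Lambda^{-1}\nabla\psi(a)\big)
\]
is a contraction with ratio $1/2$. Its fixed point is the maximizer in \eqref{e:f}. Polynomially many iterations, carried out with polynomially many bits, give the required accuracy.
\end{proof}

\begin{lemma}\label{l:random}
Let $H_0$ consist of $\Delta n$ independent uniformly random subsets of $[n]$ of size $k$. Obtain $H$ by deleting every edge that contains a vertex of degree greater than $2k\Delta$. With probability at least $0.99$, $H$ is admissible and the following hold.
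\begin{itemize}
\item[(a)] If $k=6$ and $z$ is uniform on $\{\pm1\}^n$, then $\chi(z)$ is $\lfloor n/(100\sqrt\Delta)\rfloor$-wise independent.
\item[(b)] If $k=3$, then $H$ is expanding.
\end{itemize}
\end{lemma}

\begin{proof}
By the Chernoff bound, a given edge is deleted with probability at most $ke^{-k\Delta/3}$. By Markov's inequality, at most $n$ edges are deleted with probability at least $0.995$, and then $H$ is admissible. Each of the remaining events will have probability $1-o(1)$.

(a) It suffices to show that no set of $j$ edges, with $1\le j\le n/(100\sqrt\Delta)$, covers every vertex an even number of times. Such edges would lie in a set of $3j$ vertices. For a given $j$, this has probability at most
\[
\binom{\Delta n}j\binom n{3j}\Big(\frac{3j}n\Big)^{6j}\le\Big(\frac{27e^4\Delta j^2}{n^2}\Big)^j .
\]
This bound is at most $0.15^j$, and it tends to zero for each fixed $j$. So its sum over $j$ is $o(1)$.

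(b) We apply Lemma \ref{l:spectral} to $X=W-(6\Delta/n)J$, for which we can take $N_2=18\Delta$. Let $W_0$ be the analog of $W$ for $H_0$. For sign vectors $u$ and $u'$, the quantity $u^TW_0u'$ is a sum of $\Delta n$ independent terms, each bounded by $6$, and its mean is $(6\Delta/n)u^TJu'+O(\Delta)$. By Hoeffding's inequality, it is within $12n\sqrt\Delta$ of its mean except with probability $2e^{-2n}$. Deleting at most $n$ edges changes it by at most $6n$. A union bound over the $4^n$ pairs shows that we can take $N_1=O(\sqrt\Delta)$.

It remains to bound $N_3$. Put $q=30\Delta/\rho^2$. Fix a set of $j\le n/\rho^2$ vertices, and put $\eta=j\rho^2/n\le1$. A random edge meets this set at least twice with probability at most $3j^2/n^2$. So the probability that at least $qj$ edges do so is at most $(3e\Delta j/(qn))^{qj}\le(\eta/3)^{qj}$. There are at most $(e\rho^2/\eta)^j$ such sets, and the product of the last two bounds is at most $(\eta/2)^j$. The sum over $j$ is $o(1)$, so we may assume that no such set exists.

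Regard $W$ as the adjacency matrix of a multigraph. Every set of $j\le n/\rho^2$ vertices then spans at most $3qj$ of its edges, and so contains a vertex of degree at most $6q$ within the set. Removing such vertices one at a time, we can write any principal submatrix of $W$ of order at most $n/\rho^2$ as $Y+Y^T$, where $Y$ is nonnegative with row sums at most $6q$ and column sums at most $12\Delta$. Hence $\|Y\|_{op}\le\sqrt{72q\Delta}=O(\Delta^{0.9})$. The corresponding submatrix of $(6\Delta/n)J$ has norm at most $6\Delta^{0.8}$. So $N_3=O(\Delta^{0.9})$, and Lemma \ref{l:spectral} gives $\|X\|_{op}=O(\Delta^{0.9})$, which is at most $\Delta^{0.91}$ for large $\Delta$.
\end{proof}

\end{document}
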